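# Homology spheres of contact type in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mark and Tosun asked whether any rational homology 3-sphere other than $S^3$ embeds in standard symplectic $\mathbb R^4$ as a hypersurface of contact type. W. Chen conjectured that none bounds a rationally convex domain in $\mathbb C^2$. We show that infinitely many hyperbolic integer homology spheres do both. In fact, every Mazur-type contractible 4-manifold becomes a Weinstein domain in $\mathbb R^4$ once the framing of its 2-handle is made sufficiently negative. In the other direction, we prove Chen's conjecture for every rational homology sphere with $H_1\neq0$. More generally, a domain in $\mathbb R^4$ with connected contact type boundary and $b_1=0$ has the integral homology of a point.

## 1. Introduction

A hypersurface $Y$ in a symplectic manifold has *contact type* if some Liouville vector field defined near $Y$ is transverse to $Y$. In this paper hypersurfaces are closed and connected, and domains are compact and connected with smooth boundary. As in [MT1], rationally convex domains are required to be strictly pseudoconvex. Homology has integer coefficients unless stated otherwise.

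**Question** (Mark–Tosun [MT1, Question 1.5]). Does any rational homology sphere other than $S^3$ embed in $(\mathbb R^4,\omega_{st})$ as a hypersurface of contact type?

**Conjecture** (Chen [Ch, Conjecture 5.1]). The only rational homology sphere that bounds a rationally convex domain in $\mathbb C^2$ is $S^3$.

### Previous results

For $n\ge3$, Cieliebak and Eliashberg [CE2] proved that a domain in $\mathbb C^n$ is isotopic to a rationally convex one exactly when it has a handle decomposition without handles of index greater than $n$. For $n=2$, the known results on the Question were all obstructions.

- Nemirovski and Siegel [NS] excluded a circle bundle over $\mathbb{RP}^2$ that does bound a Stein domain in $\mathbb C^2$.
- Mark and Tosun [MT1] excluded all positively oriented Brieskorn spheres, by showing that the reduced Heegaard Floer contact invariant of a contact type hypersurface must vanish. They also proved the Conjecture for polynomially convex domains.
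- Wu [Wu] excluded an infinite family of contact branched double covers.
- Mark and Tosun [MT2] extended their obstruction to Weinstein domains in many rational surfaces. Cavallo and Matkovič [CM] gave an obstruction for negative definite Seifert spaces.

No example other than $S^3$ was known; see [MT2, §1.1].

### New results

Let $B_k=\natural^k(S^1\times B^3)$, and let $P_1,\dots,P_k\subset\partial B_k$ be the belt spheres of its 1-handles. Let $L_0=\gamma_1\cup\dots\cup\gamma_k\subset \partial B_k$ be the standard link. Thus $\gamma_i$ meets $P_i$ transversally in one point and misses the other $P_j$.

Let $L=K_1\cup\dots\cup K_k\subset\partial B_k$ be any link with $K_i$ freely homotopic to $\gamma_i$ for each $i$. Fix a reference framing, so that the framings of $L$ are indexed by $\mathbf n\in\mathbb Z^k$. Attaching 2-handles to $B_k$ along $L$ with framing $\mathbf n$ gives a contractible manifold $W_L(\mathbf n)$. For $k=1$ these are exactly the *Mazur-type manifolds*, the contractible 4-manifolds with one handle of each index $0,1,2$.

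**Theorem A.** *For every such link $L$ there is an integer $n_0$ with the following property. If $n_i\le n_0$ for all $i$, then $W_L(\mathbf n)$ carries a Weinstein structure that embeds symplectically in $(\mathbb R^4,\omega_{st})$. Moreover, $W_L(\mathbf n)$ is then diffeomorphic to a rationally convex domain in $\mathbb C^2$.*

Some condition on the framing is necessary. The Brieskorn sphere $\Sigma(2,5,7)$ bounds a Mazur-type manifold [AK], and it is excluded by [MT1].

**Corollary 1.1.** *There are infinitely many pairwise non-homeomorphic hyperbolic integer homology spheres $Y$, with contact structures $\xi$, such that:*

1. *$(Y,\xi)$ is a hypersurface of contact type in $(\mathbb R^4,\omega_{st})$, and $Y$ bounds a contractible rationally convex domain in $\mathbb C^2$.*
2. *$(Y,\xi)$ is a hypersurface of contact type in $\mathbb{CP}^2$, and $HF_{red}(Y)\ne0$.*
3. *There are Liouville homology cobordisms from $(S^3,\xi_{st})$ to $(Y,\xi)$ and from $(Y,\xi)$ to $(S^3,\xi_{st})$. There is no Weinstein cobordism from $(Y,\xi)$ to $(S^3,\xi_{st})$.*

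Part (1) answers the Question affirmatively and disproves the Conjecture. Part (2) gives a negative answer to [MT2, Question 1.10].

The second theorem shows that examples can occur only among integer homology spheres.

**Theorem B.** *Let $Y\subset(\mathbb R^4,\omega_{st})$ be a hypersurface of contact type, bounding the domain $W$. If $b_1(W)=0$, then $\widetilde H_*(W;\mathbb Z)=0$. In particular, a rational homology sphere of contact type in $\mathbb R^4$ is an integer homology sphere.*

**Corollary 1.2.**

1. *A rationally convex domain in $\mathbb C^2$ with $b_1=0$ is an integer homology ball. A simply connected one is contractible.*
2. *None of the Seifert manifolds $M_{p,\ell}=M(-\ell;\frac1p,\frac{p-1}p,\dots,\frac{p-1}p,\frac1p)$, with $2\ell+1$ singular fibres, $p\geq 2$ and $\ell\geq1$, is a hypersurface of contact type in $\mathbb R^4$.*

Part (2) settles the question at the end of [MT1], where only $(p,\ell)=(2,1)$ was known. Part (1) fails for Stein domains in $\mathbb C^2$, which can be homotopy equivalent to $\mathbb{RP}^2$ (see [NS]) or to $S^2$ [Go]. Torsion can also occur as soon as $b_1=1$, since a disc bundle over the Klein bottle is rationally convex [NS].

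### Methods and credit

The proof of Theorem A has three steps.

1. The link $L$ is smoothly concordant to $L_0$. For knots this is due to Yildiz [Yi] and Davis–Nagel–Park–Ray [DNPR]. We prove it for links by Norman's tubing trick [No].
2. Any smooth concordance can be perturbed so that it is invariant under a Liouville flow.
3. It follows that a Weinstein handlebody built on $L$ lies inside a Liouville domain built on $L_0$. The latter is a ball, whatever the framings are.

Step 2 is inspired by Dimitroglou Rizell's theorem [DR] that totally real concordances can be approximated by Lagrangian ones after stabilising their ends. Dimitroglou Rizell and Golovko [DRG] used that theorem to construct non-regular Lagrangian concordances. We give a self-contained proof of the variant we need, using corrugations of the kind familiar from convex integration.

For Theorem B we follow [MT1] in viewing the complement of $W$ as a cobordism to $S^3$. The obstruction in [MT1] uses only the canonical spin$^c$ structure of this cobordism. We use a theorem of Hutchings and Taubes [HT] that controls the sum over all spin$^c$ structures. We combine it with a doubling argument of the kind used for ribbon cobordisms in [DLVW].

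## 2. Making a concordance invariant under a Liouville flow

Let $M$ be a closed 3-manifold with a contact form $\alpha$ and Reeb field $R$. On $\mathbb R\times M$, with coordinate $s$ on $\mathbb R$, put $\lambda=e^s\alpha$ and $\omega=d\lambda$. The *Liouville field* of a primitive $\lambda'$ of $\omega$ is the vector field $V'$ with $\omega(V',\cdot)=\lambda'$. The Liouville field of $\lambda$ is $\partial_s$.

Let $S$ be a finite disjoint union of circles $\mathbb R/2\pi\mathbb Z$, and let $A=\mathbb R\times S$, with coordinates $(t,\theta)$. A *concordance* is a smooth embedding $u:A\to\mathbb R\times M$ such that
$$u(t,\theta)=(t,k_\pm(\theta))\qquad\text{for }\pm t\gg0,$$
where $k_\pm:S\to M$ are embeddings. Its *ends* are the links $L_\pm=k_\pm(S)$. No compatibility with $\alpha$ is assumed. The subscripts $t,\theta,r$ denote partial derivatives.

**Proposition 2.1.** *Let $L_-$ and $L_+$ be the ends of a concordance. After smooth isotopies of $L_-$ and $L_+$, there are a concordance $u$ with these ends and a smooth function $G:\mathbb R\times M\to\mathbb R$ such that:*

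1. *$G=0$ for $s\ll0$, and $G$ is independent of $s$ for $s\gg0$;*
2. *along $u$, the Liouville field of $\lambda+dG$ is a positive multiple of $u_t$.*

For a concordance $u$ put
$$f=f_u=\omega(u_t,u_\theta),$$
so that $u^*\omega=f\,dt\wedge d\theta$. On the ends, $f=e^t\alpha(k_\pm')$. The plan is to perturb $u$ until the zero set of $f$ consists of lines $\mathbb R\times\{\theta\}$. The Liouville field can then be written down explicitly.

### 2.1. Perturbing along a vector field

Call a function on $A$ *stationary* if it is independent of $t$ for $t\gg0$ and for $t\ll0$. Stationary smooth functions are bounded. Call a vector field $\nu$ along $u$ *cylindrical* if, on both ends, it is tangent to $M$ and independent of $t$. Call it *positive* if it is cylindrical and
$$\omega(u_t,\nu)>0\quad\text{everywhere.}$$
Positive fields exist. For example, take $Ju_t$, where $J$ is a translation invariant $\omega$-compatible almost complex structure with $J\partial_s=R$.

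Let $\nu$ be positive. Extend it to a vector field on $\mathbb R\times M$ that is tangent to $M$ and independent of $s$ on both ends. Let $U(t,\theta,r)$ be the image of $u(t,\theta)$ under the time $r$ flow of this extension. For a function $h$ on $A$ set
$$u^h(t,\theta)=U(t,\theta,h(t,\theta)),\qquad \nu^h(t,\theta)=U_r(t,\theta,h(t,\theta)).$$

**Lemma 2.2.** *Let $C\subset A$ be a closed set that is translation invariant on the ends. Suppose that $\nu$ is nowhere tangent to $u$ on $C$. Then there is $\varepsilon>0$ such that $\omega(U_t,U_r)>0$ for $|r|\le\varepsilon$, and such that the following hold for every smooth stationary $h$ supported in $C$ with $|h|<\varepsilon$.*

1. *$u^h$ is a concordance, and its ends are isotopic to those of $u$.*
2. *$\nu^h$ is positive along $u^h$, and it is nowhere tangent to $u^h$ on $C$.*
3. *With the derivatives of $U$ evaluated at $r=h(t,\theta)$,*
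$$f_{u^h}=\omega(U_t,U_\theta)+h_\theta\,\omega(U_t,U_r)+h_t\,\omega(U_r,U_\theta).\tag{2.1}$$

*Proof.* The map $U$ is injective on $A\times\{0\}$ and is an immersion near $C\times\{0\}$. On the ends it has the form $(t,U_\pm(\theta,r))$, so the usual compactness argument applies. It gives $\varepsilon>0$ such that:

- $U$ is an immersion along $C\times[-\varepsilon,\varepsilon]$;
- $U$ is injective on $(A\times\{0\})\cup(C\times[-\varepsilon,\varepsilon])$;
- $\omega(U_t,U_r)>0$ on $A\times[-\varepsilon,\varepsilon]$.

Hence $u^{\sigma h}$ is a concordance for every $\sigma\in[0,1]$, which proves (1). Statements (2) and (3) follow from the identities $u^h_t=U_t+h_tU_r$ and $u^h_\theta=U_\theta+h_\theta U_r$. ∎

We will also reparametrise $u$ by maps $(t,\theta)\mapsto(t,\psi_t(\theta))$. Here $\psi_t$ is an isotopy of $S$ that is the identity for $t\ll0$ and constant for $t\gg0$. This replaces $f(t,\theta)$ by $\psi_t'(\theta)f(t,\psi_t(\theta))$.

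### 2.2. Proof of Proposition 2.1

**Step 1. We may assume that $u$ has a positive vector field that is nowhere tangent to it.**

Let $\nu$ be positive, and let $\bar\nu$ be its image in the normal bundle of $u$, which has rank two. After a small cylindrical perturbation, $\bar\nu$ has no zeros on the ends. After a further small compactly supported perturbation, it has only finitely many zeros $p_j=(t_j,\theta_j)$. A small compactly supported reparametrisation makes the $\theta_j$ distinct and keeps $\nu$ positive.

At $p_j$ we have $\nu=xu_t+yu_\theta$ for some $x,y\in\mathbb R$. Thus $0<\omega(u_t,\nu)=yf(p_j)$, and so $f(p_j)\neq0$. Let $e_j=\pm1$ be the sign of $f(p_j)$. We first arrange that $f$ has sign $e_j$ on the whole ray
$$\ell_j=[t_j,\infty)\times\{\theta_j\}.$$

Choose $\delta>0$ so small that the intervals $I_j=[\theta_j-\delta,\theta_j+\delta]$ are disjoint and $e_jf>0$ on $[t_j,t_j+2\delta]\times\{\theta_j\}$. The set $C=\bigcup_j[t_j+\delta,\infty)\times I_j$ contains no zero of $\bar\nu$. Let $\varepsilon$ be given by Lemma 2.2 for this set.

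The function $f/\omega(u_t,\nu)$ is stationary. Choose a constant $\kappa$ larger than the supremum of its absolute value. Choose smooth functions $\varphi_j$ supported in $I_j$ with
$$|\varphi_j|<\varepsilon,\qquad\varphi_j(\theta_j)=0,\qquad\varphi_j'(\theta_j)=e_j\kappa .$$
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Put $h=\sum_j\chi(t-t_j)\varphi_j(\theta)$. On $\ell_j$ we have $h=h_t=0$, so (2.1) gives
$$f_{u^h}=f+e_j\kappa\,\chi(t-t_j)\,\omega(u_t,\nu)\quad\text{on }\ell_j .$$
This has sign $e_j$ on all of $\ell_j$. Replace $(u,\nu)$ by $(u^h,\nu^h)$. By Lemma 2.2, the zeros of $\bar\nu$ are still exactly the $p_j$.

Next we push these zeros to infinity along the rays. Since $e^{-t}f$ is stationary, there is $\delta'>0$ such that the half-strips
$$T_j=(t_j-\delta',\infty)\times(\theta_j-\delta',\theta_j+\delta')$$
are disjoint and $f\neq0$ on them. Identify the normal bundle over $T_j$ with $T_j\times\mathbb C$, in a way that is independent of $t$ for large $t$.

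The set $T_j\setminus\ell_j$ is simply connected and contains no zero of $\bar\nu$. So on it $\bar\nu=e^{\zeta}$ for a smooth complex function $\zeta$, which is independent of $t$ for large $t$. Choose a smooth function $\rho:T_j\to[0,1]$ that is independent of $t$ for large $t$, vanishes near $\ell_j$, and equals $1$ outside the half-strip defined by $\delta'/2$. Then $e^{\rho\zeta}$, extended by $1$ over $\ell_j$, is a nowhere zero section over $T_j$. It agrees with $\bar\nu$ outside the smaller half-strip.

Lift the differences $e^{\rho\zeta}-\bar\nu$ to a cylindrical vector field $w$ along $u$, supported in $\bigcup_jT_j$. Put
$$\nu'=\nu+w-\frac{\omega(u_t,w)}{f}\,u_\theta .$$
This is well defined because $f\ne0$ on the support of $w$. It is cylindrical, its normal component never vanishes, and $\omega(u_t,\nu')=\omega(u_t,\nu)>0$. This completes Step 1.

**Step 2. We may assume that**
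$$f(t,\theta)=m(t,\theta)f_0(\theta),\tag{2.2}$$
**where $m$ is smooth and positive, $m=e^t$ for $t\ll0$, and $m=e^tm_+(\theta)$ for $t\gg0$.**

Apply Lemma 2.2 with $C=A$ to the field found in Step 1. The function
$$b=\omega(U_t,U_\theta)/\omega(U_t,U_r)$$
on $A\times[-\varepsilon,\varepsilon]$ is independent of $t$ on the ends. So $b$ and its first derivatives are bounded. Fix a new constant $\kappa>2\sup|b|$, and take $h=\frac\kappa q\sin q\theta$ for a large integer $q$. By (2.1), $f_{u^h}$ is a positive function times
$$\beta(t,\theta)=\kappa\cos q\theta+b\bigl(t,\theta,\tfrac\kappa q\sin q\theta\bigr).$$

Where $|\cos q\theta|\ge\frac12$, the function $\beta$ is nonzero and has the sign of $\cos q\theta$. Where $|\cos q\theta|\le\frac12$, we have
$$\beta_\theta=-\kappa q\sin q\theta+b_\theta+\kappa\, b_r\cos q\theta\neq0$$
once $q$ is large. So for each $t$, the function $\beta(t,\cdot)$ has exactly one zero in each component of $\{|\cos q\theta|\le\frac12\}$, and no other zeros. These zeros are simple. They depend smoothly on $t$ and are constant on the ends.

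Replace $u$ by $u^h$. By the isotopy extension theorem we can reparametrise so that the zeros do not depend on $t$. Put $f_0=\alpha(k_-')$. For every $t$, the functions $f(t,\cdot)$ and $f_0$ now have the same zeros, all simple, and the same signs. Hence $m=f/f_0$ extends to a smooth positive function on $A$. It has the stated form on the ends because $e^{-t}f$ is stationary.

**Step 3. Construction of $G$.**

Define
$$a(t,\theta)=\frac1{m(t,\theta)}\int_{-\infty}^tm(t',\theta)\,dt'>0 .$$
By (2.2), $(af)_t=f$. Also $a=1$ for $t\ll0$, and $a=1+e^{-t}a_+(\theta)$ for $t\gg0$, where $a_+$ is a smooth function on $S$.

Consider the covector field
$$\eta=a\,\omega(u_t,\cdot)-\lambda$$
along $u$. It is a section of $u^*T^*(\mathbb R\times M)$. It vanishes for $t\ll0$ and equals $a_+(\theta)\alpha$ for $t\gg0$. Its restriction to $TA$ is the 1-form $af\,d\theta-u^*\lambda$, and
$$d(af\,d\theta-u^*\lambda)=\bigl((af)_t-f\bigr)\,dt\wedge d\theta=0 .$$
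A closed 1-form on $A$ that vanishes for $t\ll0$ is exact. So $\eta|_{TA}=dg$ for a function $g$ that vanishes for $t\ll0$. For $t\gg0$ we have $g_t=\eta(\partial_s)=0$, so $g$ is stationary.

Give $\mathbb R\times M$ a product metric. Its normal exponential map defines a tubular neighbourhood of $u(A)$ of some fixed radius, which is translation invariant on the ends. Let $\chi_0$ be a cutoff function that equals $1$ near $0$ and is supported within this radius. For a normal vector $v$ at $u(p)$ set
$$G(\exp v)=\chi_0(|v|)\bigl(g(p)+\eta_p(v)\bigr),$$
and extend $G$ by zero. Then $G$ satisfies (1), and $dG=\eta$ along $u$. Therefore $\lambda+dG=\omega(au_t,\cdot)$ along $u$, which is (2). ∎

## 3. Proof of Theorem A

We use Weinstein's handle attachment [We] (see also [CE1]) in the following form. Let $\Lambda$ be a Legendrian link in the boundary of a 4-dimensional Liouville domain. One can attach 2-handles along $\Lambda$, with framing one less than the contact framing, and extend the Liouville form so that the result is again a Liouville domain. The construction takes place in an arbitrarily small neighbourhood of $\Lambda$ and depends only on the Liouville form there. If the original domain is Weinstein, so is the result.

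**Proposition 3.1.** *Let $X$ be a 4-dimensional Weinstein domain, and let $L_-,L_+\subset\partial X$ be concordant links. For every sufficiently negative framing of $L_-$, the manifold obtained by attaching 2-handles to $X$ along $L_-$ has a Weinstein structure with the following property. It embeds symplectically in a Liouville domain that is diffeomorphic to $X$ with 2-handles attached along $L_+$, with some framing.*

*Proof.* Let $(\widehat X,\lambda)$ be the completion of $X$. Put $M=\partial X$ and $\alpha=\lambda|_M$. The Liouville flow identifies the complement of the skeleton in $\widehat X$ with $(\mathbb R\times M,e^s\alpha)$.

Take $u$ and $G$ from Proposition 2.1. Extend $G$ by zero to $\widehat X$, and put $\lambda'=\lambda+dG$. Let $V'$ be the Liouville field of $\lambda'$ and $\Phi_r$ its flow. Evaluating $\omega(V',\cdot)=\lambda'$ on the Reeb field gives
$$ds(V')=1+e^{-s}dG(R).$$
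Since $dG(R)$ is bounded, this is positive for large $s$. Fix $T$ so large that:

- $ds(V')>0$ for $s\ge T$, and $G=0$ for $s\le-T+1$;
- $u(t,\theta)=(t,k_\pm(\theta))$ for $\pm t\ge T$;
- $u((-T,T)\times S)\subset(-T,T)\times M$.

Let $X_-\subset X_+\subset\widehat X$ be the compact domains bounded by $\{-T\}\times M$ and $\{T\}\times M$. Both are Liouville domains for $\lambda'$, and $\lambda'=\lambda$ near $X_-$. We regard $L_\pm$ as links in $\partial X_\pm$.

The trajectories of $V'$ that start on $L_-$ run along the concordance. They first meet $\partial X_+$ at $L_+$, and they do so transversally. Hence there are an open tubular neighbourhood $N$ of $L_-$ in $\partial X_-$ and a smooth function $\tau:N\to(0,\infty)$ such that the trajectory of $x\in N$ first meets $\partial X_+$ at time $\tau(x)$. No trajectory crosses $\partial X_-$ twice, so
$$\phi:N\to\partial X_+,\qquad\phi(x)=\Phi_{\tau(x)}(x),$$
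is an embedding. It carries $L_-$ to $L_+$. It preserves the contact structures, because $\phi^*\lambda'=e^\tau\lambda'|_N$.

Choose a smaller open tubular neighbourhood $N'$ of $L_-$ with closure in $N$. Choose a smooth function $\tau_1$ on $\partial X_-$, supported in $N$, with $0\le\tau_1\le\tau$ on $N$ and $\tau_1=\tau$ on $N'$. Put
$$X_1=X_-\cup\{\Phi_r(x):x\in N,\ 0\le r\le\tau_1(x)\}\ \subset\ X_+ .$$
Matching the flow lines of $V'$ with those of $\partial_s$ identifies $(X_1,\lambda')$ with the domain in $(\widehat X,\lambda)$ bounded by the graph $s=-T+\tau_1$. So $(X_1,\lambda')$ is a Weinstein domain diffeomorphic to $X$. Under the resulting identification $\partial X_1\cong M$, the point $\phi(x)$ corresponds to $x$ for each $x\in N'$. Near $\phi(N')$, the domains $X_1$ and $X_+$ coincide.

Every link has a $C^0$-close Legendrian approximation. So there is a Legendrian link $\Lambda\subset N'$ that is smoothly isotopic to $L_-$ within $N'$. The Legendrian link $\phi(\Lambda)$ lies in both $\partial X_1$ and $\partial X_+$. In $\partial X_1$ it has the isotopy type of $L_-$, and in $\partial X_+$ it has the isotopy type of $L_+$.

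Attach Weinstein 2-handles $\mathcal H$ along $\phi(\Lambda)$, with attaching region inside $\phi(N')$. The same handles are then attached to both domains, and we obtain an inclusion of Liouville domains
$$X_1\cup\mathcal H\ \subset\ X_+\cup\mathcal H .$$
The smaller one is Weinstein. It is obtained from $X$ by attaching handles along $L_-$, with framing one less than the contact framing of $\Lambda$.

Finally, each component of $\Lambda$ can be stabilised inside $N'$ any number of times. Each stabilisation lowers its contact framing by one. So all sufficiently negative framings occur. ∎

**Lemma 3.2.** *A link $L\subset M=\partial B_k$ whose components are freely homotopic to those of $L_0$ is concordant to $L_0$.*

*Proof.* Perturb the track of a homotopy to a generic immersion $u:A\to\mathbb R\times M$. We take $u$ to be the cylinder over $L$ for $t\le0$ and the cylinder over $L_0$ for $t\geq1$, and to map $\{0<t<1\}$ into $\{0<s<1\}$. Its only self-intersections are transverse double points $x_1,\dots,x_d$.

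For each $j$ choose one of the two preimages $y_j$ of $x_j$. Say it lies on the annulus with index $i(j)$. The spheres
$$\Sigma_j=\{1+j\}\times P_{i(j)}$$
are pairwise disjoint. Each $\Sigma_j$ meets $u(A)$ transversally in exactly one point $u(z_j)$, and $z_j$ lies on the same annulus as $y_j$. Choose disjoint embedded arcs in $A$ from $y_j$ to $z_j$ that contain no other preimages of double points.

Remove a small disc around $x_j$ from the sheet that does not contain $y_j$. Remove a small disc around $u(z_j)$ from $\Sigma_j$. Join the two boundary circles by the tube of small normal circles of $u$ along the $j$-th arc, and smooth the corners.

This replaces a disc in $A$ by another disc and removes the double point $x_j$. If the tubes are thin, it creates no new intersections. Doing this for all $j$ gives an embedding of $A$ that agrees with $u$ outside a compact set. ∎

We need two further results from the literature.

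**(G)** *The completion of a Liouville domain diffeomorphic to $B^4$ is symplectomorphic to $(\mathbb R^4,\omega_{st})$.*

Indeed, the contact structure on the boundary is fillable, hence tight [El1], hence standard [El2]. So outside a compact set, the completion is symplectomorphic to the complement of a star-shaped domain in $\mathbb R^4$. Since the completion is contractible, Gromov's theorem applies [Gr], [MS, Theorem 9.4.2].

**(CE)** [CE2, Theorem 1.5(b)] *Let $(W,J)$ be a Stein domain of complex dimension $n$, and let $\iota:W\to\mathbb C^n$ be a smooth embedding. Then $\iota$ is isotopic to a Stein deformation equivalence onto a rationally convex domain if and only if both of the following hold:*

- *$\iota^*i$ is homotopic to $J$ through almost complex structures;*
- *$\iota$ is isotopic to a symplectic embedding into $(\mathbb C^n,\omega_{st})$ of some Weinstein structure in the homotopy class determined by $J$.*

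This result of [CE2] includes the case $n=2$.

*Proof of Theorem A.* Give $B_k$ its standard Weinstein structure, that of a ball with $k$ Weinstein 1-handles. By Lemma 3.2 and Proposition 3.1, for all sufficiently negative $\mathbf n$ the manifold $W=W_L(\mathbf n)$ is a Weinstein domain inside a Liouville domain $X'$. Smoothly, $X'$ is obtained from $B_k$ by attaching 2-handles along $L_0$.

These 2-handles cancel the 1-handles, whatever their framings are. So $X'$ is diffeomorphic to $B^4$. By (G) we get a symplectic embedding
$$\iota:W\subset X'\subset\widehat{X'}\cong(\mathbb R^4,\omega_{st}).$$

Every Weinstein structure is homotopic to one induced by a Stein structure $J$ [CE1, Theorem 13.5]. The structures $J$ and $\iota^*i$ induce the same orientation on the contractible manifold $W$, so they are homotopic. By (CE), $\iota(W)$ is isotopic to a rationally convex domain. ∎

## 4. Proof of Theorem B

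### 4.1. Floer theory

We use monopole Floer theory [KM] with coefficients in $\mathbb F=\mathbb Z/2$. For a closed connected oriented 3-manifold $Y$, write
$$\widehat{HM}{}^*(Y)=\bigoplus_{\mathfrak s}\widehat{HM}{}^*(Y,\mathfrak s),$$
where $\mathfrak s$ runs over spin$^c$ structures. The exterior algebra on $H_1(Y)/\mathrm{Tors}$ acts on each summand.

Let $X$ be a connected cobordism from $Y_0$ to $Y_1$, so that $\partial X=Y_1\sqcup-Y_0$. A spin$^c$ structure $\mathfrak t$ on $X$ and an element $\sigma\in\Lambda^*(H_1(X)/\mathrm{Tors})$ determine a map
$$F^\sigma_{X,\mathfrak t}:\widehat{HM}{}^*(Y_1,\mathfrak t|_{Y_1})\to\widehat{HM}{}^*(Y_0,\mathfrak t|_{Y_0}),$$
which depends linearly on $\sigma$. We omit $\sigma$ when $\sigma=1$, and we put $F_X=\sum_{\mathfrak t}F_{X,\mathfrak t}$. We use the following four facts.

**(F1) Composition** [KM, §§3.4, 26.1]. If $X=X_0\cup_YX_1$, then
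$$F^{\sigma_0}_{X_0,\mathfrak t_0}\circ F^{\sigma_1}_{X_1,\mathfrak t_1}=\sum_{\mathfrak t|_{X_i}=\mathfrak t_i}F^{\sigma_0\wedge\sigma_1}_{X,\mathfrak t}.$$
Also $\gamma\cdot F^\sigma_{X,\mathfrak t}=F_{X,\mathfrak t}^{\gamma\wedge\sigma}$ for $\gamma\in H_1(Y_0)$. If $\mathfrak t_0$ and $\mathfrak t_1$ agree on $Y$ and $H^1(X_0)\oplus H^1(X_1)\to H^1(Y)$ is onto, then by Mayer–Vietoris the sum has exactly one term.

**(F2) Rational homology cylinders.** If $X$ is a cobordism from $S^3$ to $S^3$ with $b_1=b_2=0$, then each $F_{X,\mathfrak t}$ is an isomorphism. Indeed, $(X,\mathfrak t)$ induces an isomorphism of degree zero on $\overline{HM}_*(S^3)=\mathbb F[U,U^{-1}]$ [KM, §39.1]. The group $\widehat{HM}_*(S^3)=\mathbb F[U]$ is naturally the part of this module below a fixed degree.

**(F3) The manifold $S^1\times S^2$** [KM, §36.1]. For the torsion spin$^c$ structure $\mathfrak s_0$, the module $\widehat{HM}_*(S^1\times S^2,\mathfrak s_0)$ is free over $\mathbb F[U]$ on two homogeneous generators $\Theta_+$ and $\Theta_-$. The degree of $\Theta_-$ is one less than that of $\Theta_+$, and a generator of $H_1$ sends $\Theta_+$ to $\Theta_-$.

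**(F4) Exact cobordisms.** Let $\beta$ be a nondegenerate contact form on $Y$. The empty set of Reeb orbits is a cycle in embedded contact homology. Under Taubes's isomorphism [Ta] it gives a class
$$c(Y,\beta)\in\widehat{HM}{}^*(Y),$$
which lies in the single summand determined by $\ker\beta$. This class is nonzero for the boundary of an irrational ellipsoid, where the differential vanishes.

Let $X$ be a cobordism from $Y_0$ to $Y_1$ with a symplectic form $d\lambda$. Suppose that $\lambda$ restricts to positive nondegenerate contact forms $\beta_0$ and $\beta_1$ on the two ends. Then
$$F_X\bigl(c(Y_1,\beta_1)\bigr)=c(Y_0,\beta_0).\tag{4.1}$$
This is due to Hutchings and Taubes; see the Direct Limit and Holomorphic Curves axioms in [HT, Theorem 1.9]. It is essential below that $F_X$ in (4.1) is the sum over *all* spin$^c$ structures.

The next two lemmas have well-known analogues in Heegaard Floer theory. We include proofs.

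**Lemma 4.1.** *We have $\gamma\cdot c(Y,\beta)=0$ for every $\gamma\in H_1(Y)$.*

*Proof.* Attach a Weinstein 2-handle to the top of $([0,1]\times Y,e^s\beta)$ along a Legendrian knot representing $\gamma$. Perturb the new boundary so that its contact form is nondegenerate. Call the resulting cobordism $X$. By (4.1), $c(Y,\beta)$ is in the image of $F_X$. Since $\gamma=0$ in $H_1(X)$, we have $\gamma\cdot F_{X,\mathfrak t}=F^\gamma_{X,\mathfrak t}=0$ for every $\mathfrak t$. ∎

**Lemma 4.2.** *Let $D$ be a cobordism from $S^3$ to $S^3$ with $b_2(D)=0$. Let $\mu_1,\dots,\mu_r$ be a basis of $H_1(D)/\mathrm{Tors}$. Then $F_{D,\mathfrak u}^{\mu_1\wedge\dots\wedge\mu_r}$ is an isomorphism for every spin$^c$ structure $\mathfrak u$.*

*Proof.* Consider two cobordisms from $S^3$ to $S^1\times S^2$:
$$N_1=(S^1\times B^3)\setminus \operatorname{int}B^4,\qquad N_2=(D^2\times S^2)\setminus \operatorname{int}B^4 .$$
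Give each its spin$^c$ structure with $c_1=0$. The cobordism $N_i$ consists of a single $i$-handle, which can be cancelled by an $(i+1)$-handle. So the map it induces on $\widehat{HM}_*$ has an $\mathbb F[U]$-linear left inverse.

The image of the generator of $\widehat{HM}_*(S^3)$ is therefore homogeneous and not divisible by $U$. By (F3) it is $\Theta_+$ or $\Theta_-$. Since $\chi(N_1)=-1$ and $\chi(N_2)=1$, the degree of the first map exceeds that of the second by one. So $N_1$ gives $\Theta_+$ and $N_2$ gives $\Theta_-$. Passing to cohomology, we obtain, for these spin$^c$ structures,
$$F^\mu_{N_1}=F_{N_2},\tag{4.2}$$
where $\mu$ generates $H_1(N_1)$.

Now use induction on $r$. The case $r=0$ is (F2). For $r>0$, write $D=N_1\cup D_0$, where $N_1$ is a regular neighbourhood of the incoming $S^3$ together with an arc representing $\mu_r$. Represent the other $\mu_i$ by loops in $D_0$.

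Put $D'=N_2\cup D_0$. Then $\mu_1,\dots,\mu_{r-1}$ is a basis of $H_1(D')/\mathrm{Tors}$. Any cobordism from $S^3$ to $S^3$ has $\chi=b_2-2b_1$. Since $\chi(D')=\chi(D)+2$, it follows that $b_2(D')=0$.

Some class in $H^1(D)$ takes the value $1$ on $\mu_r$. So $H^1(D_0)\to H^1(S^1\times S^2)$ is onto, and the sums in (F1) for $D$ and $D'$ have one term each. By (4.2),
$$F_{D,\mathfrak u}^{\mu_1\wedge\dots\wedge\mu_r}=F_{D',\mathfrak u'}^{\mu_1\wedge\dots\wedge\mu_{r-1}},$$
where $\mathfrak u'$ is the spin$^c$ structure that agrees with $\mathfrak u$ on $D_0$. The right side is an isomorphism by induction. ∎

### 4.2. The complement of $W$

Let $Y=\partial W$ be as in Theorem B, with $b_1(W)=0$. Choose an irrational ellipsoid $E$ that contains $W$ in its interior. Then $Z=E\setminus\operatorname{int}W$ is a connected cobordism from $Y$ to $S^3=\partial E$.

The Mayer–Vietoris sequence for $E=W\cup Z$ gives $H^i(W)\oplus H^i(Z)\cong H^i(Y)$ for $i\ge1$. Since $H^1(W)=0$,
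$$H^1(Z)\to H^1(Y)\ \text{ is an isomorphism},\qquad H^2(Z)\to H^2(Y)\ \text{ is injective}.\tag{4.3}$$
Alexander duality gives
$$H_1(W)\cong H^2(Z),\qquad H_2(W)\cong H^1(Z),\qquad H_3(W)=0.\tag{4.4}$$
In particular, $H^2(Z)$ is finite.

**Lemma 4.3.** *The form $\omega_{st}|_Z$ has a primitive that restricts to positive contact forms on $Y$ and on $\partial E$. These forms define the given contact structure on $Y$ and the standard one on $\partial E$.*

*Proof.* Let $\beta$ be a primitive of $\omega_{st}$ near $Y$ whose Liouville field is transverse to $Y$. Let $\lambda_{st}$ be the radial primitive. The form $\beta-\lambda_{st}$ is closed and $\omega_{st}$ is exact. So Stokes' theorem gives
$$\int_Y\beta\wedge d\beta=\int_Y\lambda_{st}\wedge\omega_{st}=\int_W\omega_{st}^2>0 .$$
Thus $\beta|_Y$ is a positive contact form on $Y=\partial W$.

By (4.3) and $H^1(S^3)=0$, there is a closed 1-form $\zeta$ on $Z$ that equals $\beta-\lambda_{st}$ near $Y$ and vanishes near $\partial E$. The form $\lambda_{st}+\zeta$ is the required primitive. ∎

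*Proof of Theorem B.* Move $Y$ slightly along its Liouville field, so that its contact form $\beta$ is nondegenerate. Let $c_0\neq0$ be the class of (F4) for $\partial E$. For each spin$^c$ structure $\mathfrak t$ on $Z$ put
$$x_{\mathfrak t}=F_{Z,\mathfrak t}(c_0)\in\widehat{HM}{}^*(Y,\mathfrak t|_Y).$$
By Lemma 4.3 and (4.1),
$$c(Y,\beta)=\sum_{\mathfrak t}x_{\mathfrak t}.\tag{4.5}$$

Let $\mu_1,\dots,\mu_r$ be a basis of $H_1(Y)/\mathrm{Tors}$. Put $\sigma=\mu_1\wedge\dots\wedge\mu_r$, with $\sigma=1$ if $r=0$. We claim that
$$\sigma\cdot x_{\mathfrak t}\neq0\quad\text{for every }\mathfrak t.\tag{4.6}$$

Reversing the orientation of $Z$ gives a cobordism $-Z$ from $S^3$ to $Y$. Consider the double $D=(-Z)\cup_YZ$, a cobordism from $S^3$ to $S^3$. By (4.3) and Mayer–Vietoris, $H^1(D)\to H^1(Y)$ is an isomorphism, and $H^2(D)$ injects into the finite group $H^2(Z)\oplus H^2(Z)$. So $b_2(D)=0$, and the $\mu_i$ form a basis of $H_1(D)/\mathrm{Tors}$.

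Regard $\mathfrak t$ also as a spin$^c$ structure on $-Z$, with the same restriction to $Y$. By (4.3) there is exactly one spin$^c$ structure $\mathfrak u$ on $D$ that restricts to $\mathfrak t$ on both halves. Then (F1) and Lemma 4.2 give
$$F_{-Z,\mathfrak t}(\sigma\cdot x_{\mathfrak t})=F^\sigma_{D,\mathfrak u}(c_0)\neq0 .$$
This proves (4.6).

In particular, every $x_{\mathfrak t}$ is nonzero. By (4.3), distinct spin$^c$ structures on $Z$ have distinct restrictions to $Y$. So the terms on the right of (4.5) are nonzero and lie in distinct summands of $\widehat{HM}{}^*(Y)$. The left side lies in a single summand. Hence $Z$ has exactly one spin$^c$ structure, that is, $H^2(Z)=0$.

Now (4.5) and (4.6) say that $\sigma\cdot c(Y,\beta)\neq0$. By Lemma 4.1 this forces $r=0$. So $H^1(Z)\cong H^1(Y)=0$, and (4.4) gives $\widetilde H_*(W)=0$.

Finally, suppose that $Y$ is a rational homology sphere of contact type. Then $b_1(W)=0$, because $H^1(W)$ injects into $H^1(Y)$. So $W$ is an integer homology ball, and $Y$ is an integer homology sphere. ∎

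## 5. Proofs of the corollaries

*Proof of Corollary 1.1.* By a theorem of Myers [My, Theorem 1.1] and Thurston's hyperbolisation theorem, every free homotopy class of loops in a closed orientable 3-manifold contains a knot with hyperbolic complement. Let $K\subset S^1\times S^2$ be such a knot, homotopic to $S^1\times\{pt\}$.

The manifolds $Y_n=\partial W_K(n)$ are Dehn fillings of the exterior of $K$ along distinct slopes. By Thurston's Dehn surgery theorem [Th], they are hyperbolic for $|n|$ large. Their volumes are strictly smaller than the volume of the complement of $K$, and converge to it. So as $n\to-\infty$ they represent infinitely many homeomorphism types.

Let $W=W_K(n)$ with $n$ so negative that $Y=Y_n$ is hyperbolic and Theorem A applies. Let $\xi$ be the contact structure induced by the Weinstein structure of that theorem.

(1) This is Theorem A.

(2) After rescaling, $W$ fits in a Darboux ball of $\mathbb{CP}^2$. Conway and Tosun [CT] proved that if the boundary of a Mazur-type manifold is an irreducible L-space, then it is $S^3$. A hyperbolic manifold is irreducible, so $HF_{red}(Y)\neq0$.

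(3) Removing the 0-handle from $W$ gives the first cobordism. Lemma 4.3 gives the second.

Suppose that $Z'$ is a Weinstein cobordism from $(Y,\xi)$ to $(S^3,\xi_{st})$. We argue as Mark and Tosun do for polynomially convex domains. The union $W\cup Z'$ is a Weinstein filling of $S^3$, so it is diffeomorphic to $B^4$ [El1]. Thus $Z'$ is a homology cobordism built from $Y$ with handles of index at most two. For such a cobordism, $\pi_1(Y)\to\pi_1(Z')$ is injective and $\pi_1(S^3)\to\pi_1(Z')$ is surjective. This is Gordon's argument, in the form [DLVW, Theorem 1.14]. It gives $\pi_1(Y)=1$, a contradiction. ∎

*Proof of Corollary 1.2.* (1) By (CE), a rationally convex domain in $\mathbb C^2$ is isotopic to a symplectically embedded Weinstein domain. The boundary of that domain is connected and of contact type, so Theorem B applies. A simply connected acyclic manifold is contractible.

(2) The Seifert manifold $M_{p,\ell}$ has $2\ell+1$ singular fibres of order $p$, and its rational Euler number has absolute value $1/p$. So $H_1(M_{p,\ell})$ is finite of order $p^{2\ell}>1$, and Theorem B applies. ∎

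**What remains open.** We have not estimated the threshold $n_0$ in Theorem A. We do not know whether the domain in Theorem B must be contractible. Our results do not decide Gompf's conjecture [Go] that no Brieskorn sphere bounds a Stein domain in $\mathbb C^2$.
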